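# The optimal degree for ample cotangent bundles of complete intersections in $\mathbb P^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the intersection of two general hypersurfaces of degree $d$ in $\mathbb P^4$ has ample cotangent bundle exactly when $d\ge 9$. The bound known before was $34$. Next we treat complete intersection surfaces of any codimension whose degrees have a common factor, and show that a very general one has nef cotangent bundle if and only if $c_1^2\ge c_2$. We also find the least degree in which Gieseker's bundles on the plane are ample.

## 1. Introduction - Background and Results

Debarre [D] conjectured that the intersection of at least $N/2$ general hypersurfaces of large degrees in $\mathbb P^N$ has ample cotangent bundle. This was proved by Brotbek [B] for surfaces, and by Xie [X] and Brotbek–Darondeau [BD] in all dimensions. It remains to ask how large the degrees must be. The first case is that of surfaces in $\mathbb P^4$, where even the existence of an example was a question of Schneider (see [B]).

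The theorems are stated over $\mathbb C$, but the proofs pass through positive characteristic. For a coherent sheaf $E$, we denote by $\mathbb P(E)$ the space of its rank one quotients and by $L$ the tautological line bundle. We call $E$ ample or nef if $L$ is so.

Let $X\subset\mathbb P^{c+2}$ be a smooth complete intersection surface of type $(d_1,\dots,d_c)$, and put $\delta_i:=d_i-1$. The Euler and conormal sequences give, on $\mathbb P(\Omega_X)$,

$$(L^3)=c_1^2-c_2=\sigma\cdot\deg X,\qquad \sigma:=\sum_{i<j}\delta_i\delta_j-4\sum_i\delta_i+6 .$$

So $\sigma\ge0$ if $\Omega_X$ is nef, and $\sigma>0$ if $\Omega_X$ is ample. For $c=2$ one has $\sigma=(d_1-5)(d_2-5)-10$.

Our first result says that this is the only obstruction for two equations of the same degree $d\geq 2$.

**Theorem 1.** *Let $d_1,d_2\ge 9$ be integers with a common prime factor. Then a general complete intersection of type $(d_1,d_2)$ in $\mathbb P^4$ has ample cotangent bundle. In particular, a general complete intersection of type $(d,d)$ has ample cotangent bundle if and only if $d\ge9$.*

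For surfaces in $\mathbb P^N$, the best earlier bounds that I know are $d_i\ge(8N+2)/(N-3)$, due to Brotbek [B], and $d_i\ge 2+40/(N-3)$, due to Coskun and Riedl [CR]. In $\mathbb P^4$ they read $34$ and $42$. They need no common factor.

For nefness we obtain the sharp statement in every codimension.

**Theorem 2.** *Let $c\ge2$ and $d_1,\dots,d_c\ge2$. Assume that some prime divides at least $\min\{c,6\}$ of the $d_i$. Then a very general complete intersection surface of type $(d_1,\dots,d_c)$ has nef cotangent bundle if and only if $c_1^2\ge c_2$.*

Evaluating $\sigma$ for equal degrees, we get:

**Corollary 3.** *The intersection of $c$ very general hypersurfaces of degree $d$ in $\mathbb P^{c+2}$ has nef cotangent bundle if and only if $d\ge d(c)$, where $d(c)$ is given below. In this range the cotangent bundle is also big.* ∎

| $c$ | $2$ | $3$ | $4$ | $5,6,7$ | $\ge 8$ |
|---|---|---|---|---|---|
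| $d(c)$ | $9$ | $5$ | $4$ | $3$ | $2$ |

The method also applies to Gieseker's examples of ample bundles without sections ([G], [L, Example 6.3.17]).

**Theorem 4.** *The cokernel of a general map $\mathcal O(-d)^{\oplus2}\to\mathcal O(-1)^{\oplus4}$ on $\mathbb P^2$ is ample if and only if $d\ge7$.*

Gieseker proved ampleness for large $d$. Coskun and Huizenga [CH, Section 5] noted that $d\ge7$ is necessary and left the optimal value open.

I expect a general complete intersection surface of general type with $c_1^2>c_2$ always to have ample cotangent bundle. This is not proved here. In particular, the method says nothing about coprime degrees in $\mathbb P^4$.

The proof has three steps, each with a precedent.

- We reduce modulo a prime dividing the degrees and degenerate inseparably, a device used by Kollár [Ko] for non-rationality. Here it replaces $\Omega_X$ by a cokernel on a fixed surface.
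- We make the map defining this cokernel drop rank along a curve, which gives nefness. This is a rank two analogue of specializing points onto a curve, as in Küchle [Ku].
- We pass to ampleness by a codimension count in the family of pointed threefolds. A different count on pointed families appears in [CR].

## 2. Proof of Theorems

We use the following standard fact [EGA, 9.6.4]. For a projective morphism to an integral noetherian scheme and a line bundle on the source, the set of fibres on which the bundle is ample is open. No flatness is needed. It follows that a line bundle which is nef on one fibre is nef on the generic fibre.

Let $S$ be a smooth projective surface over an algebraically closed field $k$, with hyperplane class $H$. We fix:

- a vector bundle $F$ of rank $r+2$ on $S$, and positive integers $d_1,\dots,d_r$;
- subspaces $U_i\subset H^0(F(d_i))$ which generate $F(d_i)$;
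- a surjection $v:F\to\mathcal O^{\oplus2}$, with kernel $K$.

Put $W_i:=U_i\cap H^0(K(d_i))$, $U:=\prod U_i$ and $W:=\prod W_i$. An element $u\in U$ is a map $\bigoplus\mathcal O(-d_i)\to F$. We write $V(u)$ for its cokernel and $Y(u):=\mathbb P(V(u))\subset\mathbb P(F)$. For general $u$ the sheaf $V(u)$ is locally free of rank two, since the rank drops in codimension three.

For $u\in W$, let $G(u)$ be the cokernel of $u$ as a map to $K$, and let $B(u):=\mathbb P(G(u))$. This is the zero scheme of $r$ sections on the $(r+1)$-fold $\mathbb P(K)$. So all its components have positive dimension. If it is a curve, then, since $c(K)=c(F)$,

$$(L.B(u))=s:=(c_1^2-c_2)\Big(F-\bigoplus\mathcal O(-d_i)\Big).$$

By base points of $W_i$ we mean base points on $\mathbb P(K)$. They are finite in number if $W_i\to K(d_i)\otimes k(x)$ has corank at most one for all $x$ and is onto for all but finitely many $x$.

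**Lemma (2.1).** *Let $u\in W$, and suppose that $\dim B(u)\le 1$ and that $L$ is nef on $B(u)$. Then $L$ is nef on $Y(u)$. If $L$ is ample on $B(u)$, then $(L^{\dim Z}.Z)>0$ for every subvariety $Z\subset Y(u)$ not contained in $\mathbb P(\mathcal O^{\oplus 2})$.*

*Proof.* The bundle $L$ is nef on $\mathbb P(\mathcal O^{\oplus2})=S\times\mathbb P^1$ and ample on the fibres over $S$. Let $Z$ be a subvariety contained neither in $\mathbb P(\mathcal O^{\oplus2})$ nor in a fibre. Then $G(u)\to L$ is non-zero at the generic point of $Z$. Hence $Z$ maps onto a curve $C$ in the support of $G(u)$.

Since $\dim B(u)\leq 1$, the sheaf $G(u)$ has rank one at the general point of $C$. Its pull-back to the normalization of $C$, modulo torsion, is a line bundle $G'$. The degree of $G'$ is the degree of $L$ on the component of $B(u)$ over $C$. On the normalization of $Z$, the bundle $L$ is the pull-back of $G'$ plus an effective divisor.

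Taking $Z$ to be a curve, we see that $L$ is nef. For $n=\dim Z$ we then have $(L^n.Z)\ge(L^{n-1}.G'.Z)$, which is positive if $\deg G'>0$. ∎

**Lemma (2.2).** *Assume $s\ge0$. Suppose that, for some $m\ge0$, there are $u_1\in W_1,\dots,u_m\in W_m$ whose common zero set $P'\subset\mathbb P(K)$ is irreducible of codimension $m$. Suppose also that $W_{m+1},\dots,W_r$ have finitely many base points. Then $V(u)$ is nef at the generic point $u$ of $U$.*

*Proof.* Consider the tuples $(y,u_{m+1},\dots,u_r)$ such that $y\in P'$ is not a base point and all $u_i$ vanish at $y$. They form a vector bundle over an irreducible variety. So, at the generic point of $\prod_{i>m}W_i$, the scheme $B(u)$ is empty or an irreducible curve. Its geometric components are conjugate and its total degree is $s\ge 0$. Thus $L$ is nef on it. By Lemma (2.1), $L$ is nef on one fibre of the family $Y(u)$, and hence on the generic one. ∎

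We call $u\in W$ *good* if $B(u)$ is a curve on which $L$ is ample.

**Lemma (2.3).** *Let $r=2$ and $\dim W\ge5$, and let $W_1,W_2$ have finitely many base points. Suppose that the $u$ which are not good have codimension at least $3$ in $W$, and that those with $\dim B(u)\ge2$ have codimension at least $4$. Then $V(u)$ is ample for general $u\in U$.*

*Proof.* By Lemma (2.1), $L$ is nef on the generic fibre over the projective space of lines in $U$. Suppose it is not ample there. By the Nakai–Moishezon criterion, this fibre contains an integral subscheme $N$ of dimension $n\ge1$ with $(L^n.N)=0$.

Let $\mathcal P:=\{(u,y)\mid y\in Y(u)\}$. This is a vector bundle of rank $\dim U-2$ over the fivefold $\mathbb P(F)$. Let $\mathcal N\subset\mathcal P$ be the cone over the closure of $N$. It has codimension $3-n\le2$, and it contains $(0,y)$ for each $y$ in its image in $\mathbb P(F)$. That image has dimension at least $n+2$.

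A point $y\notin\mathbb P(\mathcal O^{\oplus2})$ restricts to a point $y'\in\mathbb P(K)$. Let $P^\circ$ be the open set of those $y$ for which $y'$ is defined and is not a base point. Its complement consists of the threefold $\mathbb P(\mathcal O^{\oplus2})$ and finitely many planes.

If the image of $\mathcal N$ missed $P^\circ$, then $n=1$ and $\mathcal N$ would be the whole preimage of $\mathbb P(\mathcal O^{\oplus2})$. A multiple of $N$ would then have degree $L(L+d_1H)(L+d_2H)=d_1d_2(H^2)>0$, computed on $S\times\mathbb P^1$. This is absurd.

Therefore $\mathcal N$ meets
$$\mathcal P_W:=\{(u,y)\in W\times P^\circ\mid y'\in B(u)\},$$
at least along the zero section. This variety is irreducible of dimension $\dim W+3$. As $\mathcal P$ is smooth, $\dim(\mathcal N\cap\mathcal P_W)\ge\dim W+1$.

The fibre of $\mathcal P_W$ over $u$ has dimension at most $\dim B(u)+2$, and $\dim B(u)=3$ only for $u=0$. By our assumptions, the pairs with $u$ not good form a set of dimension at most $\dim W$. So there is $(u,y)\in\mathcal N$ with $u$ good and $y\in P^\circ$.

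Choose a discrete valuation of the function field of $N$ centred at $([u],y)$. The corresponding flat limit of $N$ is an effective $n$-cycle on $Y(u)$, over an extension of $k$, which passes through $y$ and has $L^n$-degree zero. Since $L$ is nef on $Y(u)$, every component has degree zero. This contradicts Lemma (2.1). ∎

We next describe good elements when $S=\mathbb P^2$ and $r=2$. For $u\in W$, the determinant $\det u=u_1\wedge u_2$ is a form, whose degree we call $\kappa$. Let $\mathfrak a(u)$ be the ideal sheaf of the entries of $u$ as a map to $K$.

If $x$ is an isolated zero of $u$, the line $\mathbb P(K_x)$ occurs in $B(u)$ with some multiplicity $\nu_x$. This is the intersection number at $x$ of $\xi(u_1)$ and $\xi(u_2)$, for a generic linear functional $\xi$ in a local frame of $K$. It is upper semicontinuous in $u$.

We call $u$ *mild* if $\det u\ne0$ and either $u$ has no zero, or $\mathfrak a(u)=\mathfrak m_x$ and $\nu_x\le2$ for some point $x$. Finally, put
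$$I(u):=\{\dot u_1\wedge u_2+u_1\wedge\dot u_2\mid \dot u\in W\}\subset H^0(\mathcal O(\kappa)).$$

**Lemma (2.4).** *Let $s\ge3$. Let $W^\circ\subset W$ be an open set of mild elements whose complement has codimension at least $3$. Suppose that for every $u\in W^\circ$ and every factorization $\det u=f_1f_2$ into coprime non-constant forms, the restriction of $I(u)$ to the scheme $Z=\{f_1=f_2=0\}$ has dimension at least $3$. Then the $u$ which are not good have codimension at least $3$.*

*Proof.* Suppose $u$ is mild and $\det u$ is a power of an irreducible form. Then $B(u)$ has exactly one component not contained in a fibre. Counted with multiplicity, it has degree at least $s-2>0$. So $u$ is good.

Now consider the scheme of triples $(u,f_1,f_2)$ as in the statement. A tangent vector satisfies
$$\dot u_1\wedge u_2+u_1\wedge\dot u_2=\dot f_1f_2+f_1\dot f_2 .$$
This imposes at least three conditions on $\dot u$. By coprimality, $\dot u$ determines $(\dot f_1,\dot f_2)$ up to a multiple of $(f_1,-f_2)$. So the scheme has dimension at most $\dim W-2$. Its fibres over $W$ have positive dimension, so its image has codimension at least $3$. ∎

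We now connect these cokernels with cotangent bundles. Let $p$ be a prime dividing $d_1,\dots,d_r$, where $r\le c$, and let $k$ have characteristic $p$. Let $S\subset\mathbb P^{c-r+2}$ be a smooth complete intersection of type $(d_{r+1},\dots,d_c)$, with coordinates $x_j$. Thus $S=\mathbb P^2$ if $r=c$.

If $a$ is a form of degree $d$ divisible by $p$, then $da$ is a section of $\Omega_S(d)$. These sections generate $\Omega_S(d)$, because $d(x_jx_l^{d-1})=x_l^d\,d(x_j/x_l)$. We put

$$F:=\Omega_S\oplus\mathcal O(-1)^{\oplus r},\qquad U_i:=\{(da,b_1,\dots,b_r)\mid \deg a=d_i,\ \deg b_j=d_i-1\}.\tag{$*$}$$

Then $s=\sigma\cdot\deg S$.

**Lemma (2.5).** *In the situation $(*)$, suppose that the generic $V(u)$ is ample (resp. nef). Then a general (resp. very general) complex complete intersection surface of type $(d_1,\dots,d_c)$ has ample (resp. nef) cotangent bundle.*

*Proof.* After enlarging $k$, choose $u=(da_i,b_{i1},\dots,b_{ir})_i$ such that $V(u)$ is locally free of rank two and ample (resp. nef). Adjoin variables $z_1,\dots,z_r$ and set $h_i:=a_i+\sum_jz_jb_{ij}$. Define $X_t\subset\mathbb P^{c+2}$ by the equations of $S$ together with

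$$z_i^{d_i}+t\,h_i=0\qquad(1\le i\le r).$$

On the total space, let $\mathcal V$ be the quotient of the pull-back of $\Omega_{\mathbb P^{c+2}}$ by the $dh_i$ and by the differentials of the equations of $S$. Since $p\mid d_i$, we have $\mathcal V|_{X_t}=\Omega_{X_t}$ for $t\ne0$. On the other hand, $X_0$ is supported on $S=\{z=0\}$, and $\mathcal V|_S=V(u)$.

So, for generic $t$, all fibres of $\Omega_{X_t}$ have dimension at most two. Hence $X_t$ is a smooth surface, and $\Omega_{X_t}$ is ample (resp. nef). The smooth complete intersections of our type form a family over an open subset of an affine space over $\mathbb Z$. Its generic fibre therefore has the same property, and the assertion over $\mathbb C$ follows. ∎

On $\mathbb P^2$ we write $o_0,o_1,o_2$ for the coordinate points and $\partial_j$ for $\partial/\partial x_j$.

**Lemma (2.6).** *In the situation $(*)$, let $r=c=2$ and $d_1,d_2\ge6$. One can choose $v$, a product $Q$ of two linear forms, and a finite set $E\subset\{Q=0\}$ with the following properties.*

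1. *The projection $F\to\Omega_S$ identifies $K$ with a sheaf between $Q\,\Omega_S$ and $\Omega_S$. It identifies $W_i$ with the space of those $da$ which lie in $K(d_i)$.*
2. *$W_i$ generates $K(d_i)$ outside $E$, and has no common zero.*

*If $d_1,d_2\ge9$, then moreover:*

3. *Each line of $Q$ contains four points at which the sections in $W_i$ take arbitrary prescribed values.*
4. *For $e\in E$, the sections in $W_i$ vanishing at $e$ have no other common zero on $Q$. Also, there is $u\in W$ with an isolated zero at $e$ and $\nu_e=1$.*

*Proof.* We take
$$v(\alpha,b)=(w_1(\alpha),w_2(\alpha))+Mb,$$
where $w_1,w_2$ are vector fields and $M$ is a $2\times 2$ matrix of linear forms with $\det M=Q$. Then (1) follows from Cramer's rule.

Write $d=d_i$. By (1), $d(Q^2g)\in W_i$ for all forms $g$ of degree $d-4$. These sections generate $K(d)$ off $Q$. So it remains to work along $Q$.

*Case $p\ne2$.* Take
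$$v=\big(w_1(\alpha)+x_1b_1,\ w_2(\alpha)+x_2b_2\big),\qquad w_1=x_0\partial_1+x_2\partial_0,\quad w_2=x_0\partial_2+x_1\partial_0,$$
with $Q=x_1x_2$ and $E=\{o_1,o_2\}$. The field $w_j$ has no zero on the line $x_j=0$, and $w_1,w_2$ are independent at $o_0$. So $v$ is surjective.

For $2\le j\le d-2$, put
$$P_j:=x_0^{d-j}x_2^j+j\,x_0^{d-j-2}x_1x_2^{j+1},$$
and let $P_j'$ be obtained by exchanging $x_1$ and $x_2$. Since $p\mid d$, one has $x_1\mid w_1(P_j)$ and $x_2\mid w_2(P_j)$. Thus $dP_j$ and $dP_j'$ lie in $W_i$.

At a point with $x_1=0$ and $x_0x_2\ne0$, coordinates on the fibre of $K$ are the restriction of $\alpha$ to the line and $w_1(\alpha)/x_1$. In these coordinates $d(Q^2g)=(0,2x_0x_2^2g)$, while $dP_j$ has first coordinate $j(x_2/x_0)^{j-1}$. This proves generation at such points. It also proves (3), because at least four of $2,\dots,7$ are prime to $p$.

At $o_0$, in the coordinates $w_j(\alpha)/x_j$, the sections $dP_2$ and $dP_2'$ have values $(0,2)$ and $(2,0)$. At $o_2$ we have $dP_{d-2}\ne0$. By symmetry, (2) follows.

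The sections $dP_2$, $dP_2'$ and $dP_{d-2}'$ vanish at $o_2$ and have no other common zero on $Q$. Near $o_2$, set $x_2=1$ and use the coordinates $(\partial_1a,\ w_1(a)/x_1)$ on $K$. The forms $x_1^2x_2^{d_1-2}$ and $x_0x_1^2x_2^{d_2-3}$ give the sections $(2x_1,2x_0)$ and $(2x_0x_1,\ x_1+2x_0^2)$. For this pair $\nu=1$, which proves (4).

*Case $p=2$.* Take
$$v=\big(w_1(\alpha)+x_2b_1,\ w_2(\alpha)+x_1b_1+x_2b_2\big),\qquad w_1=x_0\partial_1+x_1\partial_2,\quad w_2=x_0\partial_2,$$
with $Q=x_2^2$ and $E=\{o_0\}$. The field $w_1$ has no zero on $x_2=0$, and $w_1,w_2$ are independent at $o_0$. So $v$ is surjective. Direct substitution shows that the following triples $(da,b_1,b_2)$ are sections of $K(4)$.

| | $a$ | $b_1$ | $b_2$ |
|---|---|---|---|
| $\tau_1$ | $x_0x_1^3+x_0^2x_1x_2$ | $x_0^3$ | $0$ |
| $\tau_2$ | $x_0x_1x_2^2$ | $x_0^2x_2$ | $x_0^2x_1$ |
| $\tau_3$ | $x_0x_2^3$ | $x_0x_1x_2$ | $x_0^2x_2+x_0x_1^2$ |
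| $\tau_4$ | $x_1x_2^3$ | $x_0x_2^2+x_1^2x_2$ | $x_1^3$ |

The space $W_i$ contains $g^2\tau_j$ for all $g$ of degree $(d-4)/2$. On the line $x_2=0$, the sections $\tau_1,\tau_4$ are independent away from $o_0$, and $\tau_1(o_0)\ne0$. This gives (2). It gives (3) as well, since then $\deg g\ge3$.

The section $\tau_4$ vanishes on the line only at $o_0$. Near $o_0$, set $x_0=1$ and use the coordinates $(b_1,b_2)$ on $K$. Then $\tau_2=(x_2,x_1)$ and $\tau_3=(x_1x_2,\ x_2+x_1^2)$, so $\nu=1$ for this pair. This gives (4). ∎

## Proof of Theorem 1

For $2\le d\le8$ we have $\sigma=(d-5)^2-10<0$, and $d=1$ gives the plane. So it is enough to prove the first assertion.

We use the data of Lemma (2.6). Here $s=\sigma\ge6$ and $\kappa=d_1+d_2-5\ge13$. By (2), the $W_i$ have finitely many base points, and by (3), $\dim W\geq 5$. By Lemma (2.5), it suffices to check the remaining hypotheses of Lemmas (2.3) and (2.4).

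The sections $d(Q^3g)$ lie in $Q\cdot K$, so they vanish along $Q$. As $\deg g\ge3$, the form $Q^3g$ can have any $3$-jet at one point off $Q$, or any $1$-jets at two such points.

*Step 1: the locus where $\dim B(u)\ge2$.* By (3), the $u$ for which $\det u$ vanishes on a line of $Q$ have codimension at least $4$. Any other $u$ with $\dim B(u)\ge2$ vanishes along a curve not contained in $Q$, hence at two points off $Q$. This has codimension at least $8-4=4$.

*Step 2: mild elements.* By (2), the $u$ with a zero on $Q\setminus E$ have codimension at least $3$. The pairs $(x,u)$ with $u(x)=0$, where $x\in E$ or $x\notin Q$, form a set of dimension at most $\dim W-2$. Fix such an $x$. We claim that a general $u$ vanishing at $x$ satisfies $\mathfrak a(u)=\mathfrak m_x$ and $\nu_x\le2$.

The sections in $W_i$ vanishing at $x$ generate $K(d_i)$ off $Q\cup\{x\}$, as the sections $d(Q^3g)$ show. They have no common zero on $Q\setminus\{x\}$. For $x\in E$ this is (4). For $x\notin Q$ it follows from (2), after correcting the value at $x$ by some $d(Q^3g)$. A further zero of $u$ thus imposes four conditions off $Q$, and at least two on $Q$. So a general $u$ has none.

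The local conditions at $x$ are open, so one example is enough. For $x\in E$ it is given by (4). For $x\notin Q$, take local coordinates $X,Y$ and $u_i=da_i$, with $a_1\equiv XY$ and $a_2\equiv X^2Y$ modulo $\mathfrak m_x^4$. The entries of $da_1$ generate $\mathfrak m_x$. On the curve $\xi(da_1)=0$, the function $\xi(da_2)$ has leading term $-\xi_2X^2$. So $\nu_x=2$, and the claim follows.

Together with Step 1, this gives an open set $W^\circ$, with complement of codimension at least $3$, on which $u$ is mild and $\det u$ is prime to $Q$.

*Step 3: the condition on $I(u)$.* Let $u\in W^\circ$ and $\det u=f_1f_2$ be as in Lemma (2.4), with $m:=\deg f_1\le\kappa/2$. Choose an affine chart containing $Z$, with coordinates $t_1,t_2$, and trivialize $\mathcal O(1)$ and $\det K$ on it. Let $R$ be the coordinate ring of $Z$, and let $\bar I\subset R$ be the image of $I(u)$. Suppose that $\dim\bar I\le2$.

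Put $\psi_{jl}:=(Q^2dt_j)\wedge u_l\in R$, the product being taken in $\det K$. For a polynomial $g$ of degree at most $4$, we have
$$g\,Q^2dt_j=d(Q^2t_jg)-t_j\,d(Q^2g).$$
Both differentials on the right belong to $W_1$ and to $W_2$, because $d_i\ge9$.

Let $R_n\subset R$ be the image of the polynomials of degree at most $n$. It follows that
$$R_4\psi_{j1}+R_4\psi_{j2}\subset\bar I+t_j\bar I,$$
and the right side has dimension at most $4$. The spaces $R_n\psi_{j1}+R_n\psi_{j2}$, for $n\geq 0$, increase strictly until they equal the ideal $(\psi_{j1},\psi_{j2})$. So this equality holds for $n=4$. Hence the ideal $\mathfrak b$ generated by all four $\psi_{jl}$ lies in $\bar I+t_1\bar I+t_2\bar I$, and
$$\dim\mathfrak b\le6 .$$

On the other hand, $K\subset\Omega_S$ gives $\mathfrak b\supset Q^2\mathfrak a(u)R$. The ideal $\mathfrak a(u)$ has colength at most one. By Bézout's theorem, $\dim R=m(\kappa-m)$, and $\dim R/Q^2R\le4m$ since $f_1$ is prime to $Q$. Therefore
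$$\dim\mathfrak b\ge m(\kappa-m-4)-1\ge7,$$
as $\kappa\ge13$ and $1\le m\le\kappa/2$. This contradiction proves the theorem. ∎

## Proof of Theorem 2

Assume $\sigma\ge0$. We order the degrees so that $(*)$ applies with $r=\min\{c,6\}$. By Lemma (2.5), we need only find $v$ satisfying the hypotheses of Lemma (2.2).

First, $e:=\sum_{j\ne i}\delta_j\ge5$ for every $i$. Indeed, $1\le e\le4$ would give
$$\sigma\le(e-4)+\tfrac12e(e-1)-4e+6<0 .$$

*Case $c=2$.* Here $d_1,d_2\ge6$, and Lemma (2.6) applies.

*Case $c\ge6$.* Choose coordinates such that $x_0,x_1,x_2$ have no common zero on $S$. Put
$$v=(x_0b_1+x_1b_2+x_2b_3,\ \ x_0b_4+x_1b_5+x_2b_6).$$
The exact forms and the Koszul syzygies show that every $W_i$ generates $K(d_i)$.

*Case $3\le c\le5$.* Write the sections of $F$ as $(\alpha,\beta,\gamma)$, with $\beta=(\beta_0,\beta_1,\beta_2)$ and $\gamma=(\gamma_j)_{0\le j\le c-4}$. Put $\partial:=\partial_0+\partial_1+\partial_2$ and $w:=(x_0+x_1+x_2)\partial$. For distinct scalars $\mu_0,\mu_1,\mu_2$, set
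$$v=\Big(\sum x_j\beta_j,\ \ w(\alpha)+\sum\mu_jx_j\beta_j+\sum x_j\gamma_j\Big).$$
The $\beta$-part of $v$ is onto outside $\Delta:=\{o_0,o_1,o_2\}$, and $w$ has no zero on $\Delta$. So $v$ is surjective.

The Koszul syzygy $\theta_{jl}$, with $\beta_j=x_l$ and $\beta_l=-x_j$, is sent to $(0,(\mu_j-\mu_l)x_jx_l)$. Hence a pair $(da,\gamma)$ extends to a section in $W_i$ whenever $w(a)+\sum x_j\gamma_j$ vanishes on $\Delta$.

Let $q:=(1:1:1)$, and let $y_j=0$ be the line through $q$ and $o_j$. Note that $\partial y_j=0$. We claim that $W_i$ has finitely many base points if $d=d_i\ge3$.

Let $x\notin\Delta$. The fibre of $K$ maps onto the $(\alpha,\gamma)$-space with one-dimensional kernel. This kernel is spanned by the section of $K(3)$ formed by the $2\times2$ minors of the $\beta$-part of $v$. Forms of degree $d-1$ vanishing on $\Delta$ give all values of $\gamma$.

For $a$ we may take $x_j^{d-1}y_j$, whose differential is non-zero where $x_j\neq0$. We may also take any form in $y_0,y_1$. Together these give two independent differentials where $x_jy_j\ne0$. So the corank at $x$ is at most one, and it is zero outside the finite set where all $x_jy_j$ vanish.

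At $o_j$, let $l,l'$ be the other two indices. We obtain $c-1$ independent values as follows.

- The form $a=x_j^{d-1}y_j$ gives a value with $\alpha\ne0$ and $\gamma=0$.
- Putting one component of $\gamma$ equal to $x_j^{d-1}$, with $a$ a suitable multiple of $x_j^{d-1}x_l$, gives all values of $\gamma$.
- The form $a=x_j^{d-2}x_lx_{l'}$ gives a value with $\alpha=0$ and $\gamma=0$. Here $\beta\ne0$, because $w(a)$ vanishes only to first order at $o_j$.

This proves the claim.

It remains to treat the quadrics, for which $p=2$. There are at most $c-2$ of them, since $e\ge5$. For these we choose distinct members of the following list of $c-2$ sections of $K(2)$:

- $(d(y_0y_1),0,0)$;
- for $0\le j\le c-4$, the section $(0,\theta_{j,j+1},\gamma)$, where $\gamma_j=(\mu_{j+1}-\mu_j)x_{j+1}$ and the other component of $\gamma$, if any, is zero.

These sections are independent outside $\{q,o_0,o_2\}$, and their rank drops by at most one at these points. Every component of the zero set of $m$ of them in $\mathbb P(K)$ has codimension at most $m$, so none lies over these points. The zero set is therefore irreducible of codimension $m$, and Lemma (2.2) applies. ∎

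## Proof of Theorem 4

Here $s=d^2-8d+10$, which is negative for $2\le d\le6$. For $d\le1$ the cokernel is a sum of copies of $\mathcal O(-1)$.

Let $d\ge7$, so that $s\ge3$ and $\kappa=2d-4\geq 10$. Take $F=\mathcal O(-1)^{\oplus4}$, $U_i=H^0(F(d))$ and
$$v=\begin{pmatrix}x_0&x_1&x_2&0\\0&x_0&x_1&x_2\end{pmatrix}.$$
By Cramer's rule, $K$ is a quotient of $\bigwedge^3F$. So $K(3)$ is globally generated, and $W_i=H^0(K(d))$ maps onto the sections over any subscheme of length at most $5$.

As in the proof of Theorem 1, the $u$ with $\det u=0$, or with two zeros, have codimension at least $4$. Those with one zero $x$ have codimension $2$, and a general such $u$ has $\nu_x=1$. So $u$ is mild outside a set of codimension $3$.

Let $u$ be mild, and let $Z$ be as in Lemma (2.4). The space $I(u)$ contains all products of forms of degree $d-3\ge4$ with a set of generators of $\mathfrak a(u)$. The ideal $\mathfrak a(u)\mathcal O_Z$ has length at least $\kappa-2\ge3$. By the strict growth used in Step 3, the restriction of $I(u)$ to $Z$ has dimension at least $3$. Lemmas (2.4) and (2.3) complete the proof. ∎

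## References

[B] D. Brotbek, *Hyperbolicity related problems for complete intersection varieties*, Compos. Math. **150** (2014), 369–395.

[BD] D. Brotbek and L. Darondeau, *Complete intersection varieties with ample cotangent bundles*, Invent. Math. **212** (2018), 913–940.

[CH] I. Coskun and J. Huizenga, *Brill–Noether theorems and globally generated vector bundles on Hirzebruch surfaces*, Nagoya Math. J. **238** (2020), 1–36.

[CR] I. Coskun and E. Riedl, *Effective bounds on ampleness of cotangent bundles*, arXiv:1810.07666.

[D] O. Debarre, *Varieties with ample cotangent bundle*, Compos. Math. **141** (2005), 1445–1459.

[EGA] A. Grothendieck, *Éléments de géométrie algébrique IV, troisième partie*, Publ. Math. IHÉS **28** (1966).

[G] D. Gieseker, *p-ample bundles and their Chern classes*, Nagoya Math. J. **43** (1971), 91–116.

[Ko] J. Kollár, *Nonrational hypersurfaces*, J. Amer. Math. Soc. **8** (1995), 241–249.

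[Ku] O. Küchle, *Ample line bundles on blown up surfaces*, Math. Ann. **304** (1996), 151–155.

[L] R. Lazarsfeld, *Positivity in algebraic geometry II*, Springer-Verlag, 2004.

[X] S.-Y. Xie, *On the ampleness of the cotangent bundles of complete intersections*, Invent. Math. **212** (2018), 941–996.
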